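\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ind}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\He}{\mathbf{H}}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator*{\pr}{\mathbf{Pr}}

\title{Cube Decompositions of Gaussian Measures and\\ Learning Low-degree PTFs with Error Linear in the Noise Rate}
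\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider learning degree-$d$ polynomial threshold functions (PTFs) under the Gaussian distribution when an adversary replaces an $\opt$-fraction of the examples. For all constants $d$ and $\alpha>0$, we give a polynomial-time algorithm with error $(3/2+\alpha)\opt+\eps$. The best previous polynomial-time guarantee was $O_{c,d}(\opt^{1-c})+\eps$ for every constant $c>0$. For $d\ge3$, we show that no efficient statistical query algorithm achieves a constant below $3/2$. In the agnostic model, our algorithm is an approximation scheme, with error $(1+\alpha)\opt+\eps$.

The algorithm splits an arbitrary reweighting of the Gaussian into pieces on which any given PTF typically has sandwiching polynomials of constant degree. We obtain the pieces by covering the measure with Boolean cubes of constant dimension and analyzing polynomials on these cubes.
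\end{abstract}

\section{Introduction}

We write $\gamma$ for the standard Gaussian distribution, in any dimension. A degree-$d$ polynomial threshold function (PTF) is a function $f(x)=\Ind\{p(x)\ge0\}$, where $p:\R^n\to\R$ is a nonzero polynomial of degree at most $d$. We study how accurately such functions can be learned in polynomial time in the following model~\cite{BEK02}.

\begin{definition}[Nasty Noise or Strong Contamination]
Points are drawn independently from $\gamma$ and labeled by an unknown degree-$d$ PTF $f$. An adversary sees the whole sample and replaces at most an $\opt$-fraction of it by arbitrary labeled points. The learner receives the result and outputs $h:\R^n\to\{0,1\}$. Its error is $\pr_{x\sim\gamma}[h(x)\ne f(x)]$.
\end{definition}

Diakonikolas, Kane, Kontonis, Liu and Zarifis~\cite{DKKLZ24} achieved error $O_{c,d}(\opt^{1-c})+\eps$, for any constant $c>0$, in time $n^{O(d)}\poly_{d,c}(1/\eps)$. They asked whether error $\tilde O_d(\opt)$ or $O_d(\opt)$ is possible. We show that it is, with a constant that does not depend on $d$.

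\begin{theorem}[Main Learning Result]\label{thm:main}
Fix $d\ge1$ and $\alpha\in(0,1)$. There is an algorithm with sample and time complexity $(n/\eps)^{O_{d,\alpha}(1)}$ that has the following guarantees, each with probability at least $9/10$.
\begin{enumerate}
\item[(i)] Under strong contamination, it learns degree-$d$ PTFs to error $(3/2+\alpha)\opt+\eps$. If the adversary changes only labels, the error is at most $(1+\alpha)\opt+\eps$.
\item[(ii)] Given i.i.d.\ samples from any distribution of $(x,y)$ with $x\sim\gamma$, it outputs $h$ with $\pr[h(x)\ne y]\le(1+\alpha)\opt+\eps$. Here $\opt$ is the infimum of $\pr[f(x)\neq y]$ over degree-$d$ PTFs $f$.
\end{enumerate}
\end{theorem}

A simpler variant has linear error and keeps the $n^{O(d)}$ running time of~\cite{DKKLZ24}.

\begin{theorem}[Faster Constant-Factor Learner]\label{thm:fast}
Under strong contamination, degree-$d$ PTFs can be learned to error $100\cdot9^d\,\opt+\eps$, with probability at least $9/10$, using $n^{O(d)}\poly_d(1/\eps)$ samples and time.
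\end{theorem}

Without computational constraints, error $\opt+\eps$ is achievable~\cite{Bla26}. Nevertheless, the constant $3/2$ in Theorem~\ref{thm:main} cannot be lowered by an efficient statistical query (SQ) algorithm.

\begin{theorem}[SQ Lower Bound]\label{thm:sq}
For all $\alpha\in(0,1)$ and $C\ge1$ there is $\opt>0$ such that the following holds for all large $n$. Suppose queries are answered with respect to a distribution within total variation distance $\opt$ of the clean labeled distribution. Then no SQ algorithm making $n^C$ queries of tolerance $n^{-C}$ learns degree-$3$ PTFs to error $(3/2-\alpha)\opt$ with probability $2/3$.
\end{theorem}

\paragraph{Discussion}
Our learners are improper and do not need to know $\opt$. The exponents that depend on $d$ and $\alpha$ are very large, and we have not optimized them. In the agnostic model one cannot take $\alpha=0$, by SQ and cryptographic lower bounds that hold already for halfspaces~\cite{DKPZ21,DKR23}. We do not know whether $3/2$ is the right constant for $d\le2$.

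\subsection{Prior Work}

For halfspaces, localization gives error $O(\opt)+\eps$ in polynomial time~\cite{ABL17,DKS18}. Daniely~\cite{Dan15} obtained an agnostic approximation scheme for homogeneous halfspaces. For general $d$, the first polynomial-time guarantee was $\tilde O_d(\opt^{1/(d+1)})+\eps$~\cite{DKS18}, and to our knowledge the bound of~\cite{DKKLZ24} was the best before this work.

Error $\opt+\eps$ is achievable in time $n^{\poly(d/\eps)}$. This follows from polynomial regression in the agnostic model~\cite{KKMS08}, and was recently proved under strong contamination by Klivans, Stavropoulos, Tikhonov and Vasilyan~\cite{KSTV26}.

The closest work in method is that of Diakonikolas, Kane and Ma~\cite{DKM26} and of Diakonikolas, Iakovidis, Kane and Ma~\cite{DIKM26}. They partition space into polyhedral cells on which moments match a reference measure, and combine this with boosting. They obtain agnostic error $(1+\alpha)\opt+\eps$ for concepts that depend on a few directions. For degree-$d$ PTFs of intrinsic dimension $K$, the algorithm of~\cite{DIKM26} takes time $n^{\tilde O(d^6K^5/\alpha^4)}$ times a quasi-polynomial in $1/\eps$. Our algorithm has the same broad outline of decomposing, matching moments and iterating. Our decomposition is different, places no restriction on the intrinsic dimension, and takes polynomial time.

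\subsection{Organization}

Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:cubes} constructs the cube decomposition. Section~\ref{sec:sandwich} proves our structural result, Theorem~\ref{thm:structure}. Section~\ref{sec:learning} proves Theorems~\ref{thm:main} and~\ref{thm:fast}, and Section~\ref{sec:sq} proves Theorem~\ref{thm:sq}.

\section{Technical Overview}\label{sec:overview}

A robust learner has to work inside the region where it is still uncertain. Polynomials can behave badly under the Gaussian restricted to such a region. For example, $\sum_{i\le r}(x_i^2-1)^2\le\delta$ defines $2^r$ separate clusters, and its measure can be $\poly(\eps)$ for $r$ of order $\log(1/\eps)$. The approach of~\cite{DKKLZ24} decomposes the polynomials that define the region. We treat the region as an arbitrary set and use only its measure.

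\paragraph{Hypercontractivity from Cubes}
A set of measure $\eps$ contains a $\poly(\eps)$ fraction of all cubes with vertices $(u_0\pm u_1\pm\dots\pm u_s)/\sqrt{s+1}$, for constant $s$. We prove a covering version of this by taking conditionally independent copies, as in arguments for Gowers norms and Sidorenko's inequality~\cite{Gow01,Sze14}. Every polynomial is hypercontractive on every cube. It is therefore hypercontractive on the whole set if its mean square varies little from cube to cube. This condition can be checked by an eigenvalue computation.

If the condition fails, we split the family of cubes. A constant fraction of the information in each split, independent of $s$, is visible from a single vertex. However, a cube has $s+1$ vertices that are independent under $\gamma$. For large $s$ these facts bound the total information by $O(\log(1/\eps))$, so polynomially many parts suffice. The argument is in the spirit of correlation rounding~\cite{BRS11} and of Eldan's measure decompositions~\cite{Eld20}.

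\paragraph{Sandwiching Polynomials}
For a constant independent of $d$, we want moment matching to fool PTFs on each piece. This is known for the Gaussian itself~\cite{Kan11,STW24}. We condition on the part of the cube that is orthogonal to one vertex $x$, and we do so twice. The first conditioning determines $|p(x)|$ up to a constant factor. After the second, we find a polynomial $a$ for which $Q(p)a-P(p)$ is small in $L_2$, where $P/Q$ is a rational approximation of the threshold and $Q\ge1$. The square of this residual is a polynomial that bounds the error pointwise. This adapts a classical determinacy criterion from the moment problem~\cite{Akh65}.

\paragraph{Learning}
We maintain an explicit model of the density of each label and decompose it into pieces. A linear program tries to split the sample into parts with the same moments as the pieces. If it succeeds, the model and the sample nearly agree on $f$. If it fails, its dual gives a simple test that improves the model. The iteration is the potential argument behind dense model theorems~\cite{TTV09}.

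\section{Preliminaries}\label{sec:prelims}

\paragraph{Conventions}
Parameters declared fixed are treated as constants. Implied constants and the exponents in $\poly(\cdot)$ may depend on them, except that the constant in an exponent $n^{O(k)}$ is absolute. We assume $\eps$ is small, allow losses of $O(\eps)$, and rescale $\eps$ at the end. We use unit-cost real arithmetic and Gaussian sampling. Norms of functions on $\{\pm1\}^s$ are taken under the uniform measure, and $T_t$ is the noise operator.

Let $\Ball=\{x:\|x\|_2^2\le n/\eps\}$, so that $\gamma(\Ball)\ge1-\eps$. Let $\He(x)$ be the vector of orthonormal Hermite polynomials of degree at most $k$. Coefficients of polynomials on $\R^n$ refer to this basis. On $\Ball$ we have $\|\He(x)\|_1\le n^{O(k)}\poly(1/\eps)$.

\begin{fact}[Hypercontractivity and Paley--Zygmund; see \cite{OD14}]\label{fact:hyper}
For $F:\{\pm1\}^s\to\R$ and $0<t<1$, we have $\|T_{\sqrt t}F\|_{1+1/t}\le\|F\|_2$. If $\deg F\le k$ and $r\ge2$, then $\|F\|_r\le(r-1)^{k/2}\|F\|_2$. A nonzero random variable with $\E Y^4\le C(\E Y^2)^2$ satisfies $\pr[|Y|>\|Y\|_2/2]\ge9/(16C)$.
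\end{fact}

\begin{fact}[\cite{CW01}]\label{fact:cw}
A nonzero polynomial $q$ of degree at most $k$ satisfies $\gamma(|q|\le t\|q\|_{L_2(\gamma)})\le O(kt^{1/k})$. Consequently, if $\mu\le M\gamma$ is a probability measure, the coefficient vector of $q$ has Euclidean norm at most $\poly(M)\E_\mu|q|$.
\end{fact}

\paragraph{Weights}
An \emph{$M$-weight} is a function $w$ with values in $[0,M]$, given by a randomized procedure whose output on $x$ lies in $[0,M]$ and has mean $w(x)$. We always take $M\ge1$, and weights on $\R^n$ vanish outside $\Ball$. We identify $w$ with the measure $w\,d\gamma$, and write $w(g)=\int gw\,d\gamma$ and $|w|=w(1)$. Such integrals can be estimated by sampling. In running times, a call to the input weight counts as one step. A \emph{random piece} of $w$ is a random weight $\rho$ with $\E\rho(x)\le w(x)$ for every $x$.

\paragraph{Cubes}
Let $s+1$ be a power of two. A \emph{cube} is a tuple $X=(u_0,\dots,u_s)\in(\R^n)^{s+1}$. Its vertices are
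\[
x_\omega=\frac{u_0+\sum_{i=1}^s\omega_iu_i}{\sqrt{s+1}},\qquad\omega\in\{\pm1\}^s,
\]
and its \emph{root} is $x=x_{\one}$. The rows of a normalized Hadamard matrix select $s+1$ vertices: the root, and $s$ others that we collect in a vector $z$. The map $X\mapsto(x,z)$ is orthogonal, so these vertices are independent under $\gamma$. In these coordinates,
\begin{equation}\label{eq:root}
x_\omega=c(\omega)\,x+b(\omega,z),\qquad c(\omega)=\frac{1+\sum_i\omega_i}{s+1},
\end{equation}
where $b$ is affine in $\omega$. For a polynomial $q$ on $\R^n$, put $q_X(\omega)=q(x_\omega)$ and $\bar q(X)=\E_\omega q_X(\omega)$. Then $\deg q_X\le\deg q$.

A \emph{cube weight} is a weight $W$ on cubes that is invariant under $u_i\mapsto-u_i$ for each $i\ge1$, and vanishes unless all vertices lie in $\Ball$. Its \emph{slices} are the weights $W^z(x)=W(x,z)$, and its \emph{marginal} is $W^\circ=\E_{z\sim\gamma}W^z$. For each fixed $\omega$, the functions $q_X$ and $\xi\mapsto q_X(\omega\xi)$ have the same law under $W$. So the root may be replaced by a uniformly random vertex. We refer to this as \emph{symmetry}.

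\section{Efficient Cube Decomposition}\label{sec:cubes}

\begin{definition}[Balanced Cube Weight]
Let $\pi=W/|W|$ and $\mu=W^\circ/|W|$. The cube weight $W$ is \emph{$(K,\lambda)$-balanced} if $\Var_\pi(\bar q)\le\lambda\Var_\mu(q)$ for all polynomials $q$ of degree at most $K$.
\end{definition}

\begin{proposition}[Balanced Decomposition]\label{prop:tree}
Fix $K\ge1$ and $\lambda,\alpha\in(0,1)$. There are a constant $s$ and an algorithm that, given an $M$-weight $w$, runs in time $n^{O(K)}\poly(M/\eps)$ and outputs at most $M'=\poly(M/\eps)$ cube weights $W_j$, each bounded by $M'$, with $\sum_jW_j^\circ\le w$. With probability at least $1-\eps/M$, every $W_j$ is $(K,\lambda)$-balanced and $\sum_j|W_j|\ge(1-\alpha)|w|-2\eps$.
\end{proposition}

\subsection{Covering a Weight by Cubes}

\begin{lemma}\label{lem:lift}
Fix $s$. From an $M$-weight $w$ we can construct a cube weight $W$, bounded by $\poly(M/\eps)$ and evaluated in time $n\cdot\poly(M/\eps)$, such that $W^\circ\le w$ and $|W|\ge|w|-\eps$.
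\end{lemma}

\begin{proof}
For $i=0,\dots,s$ we construct an $M_i$-weight $W_i(v,U)$, where $U=(u_1,\dots,u_i)$. It will be invariant under each sign change $u_j\mapsto-u_j$, and its marginal on
\[
x^{(i)}=\frac{\sqrt{s+1-i}\;v+u_1+\dots+u_i}{\sqrt{s+1}}
\]
will be at most $w$. We start from $W_0=w$ and finish with $W=W_s$ and $u_0=v$.

For $i<s$, let $\sigma=1/(s+1-i)$ and $v_\pm=\sqrt{1-\sigma}\,v'\pm\sqrt\sigma\,u_{i+1}$. Then $x^{(i+1)}(v',U,u_{i+1})=x^{(i)}(v_+,U)$. Under $\gamma$, the vectors $v_\pm$ have correlation $1-2\sigma\ge0$. Hence there is a jointly Gaussian vector $\zeta$, independent of $U$, given which $v_+$ and $v_-$ are i.i.d. Put $D=\E[W_i(v_+,U)\mid\zeta,U]$ and $T=\lceil sM_i/\eps\rceil$, and define
\[
W_{i+1}(v',U,u_{i+1})=W_i(v_+,U)\,W_i(v_-,U)\,\E\Big[\frac1{M_i}\sum_{t=0}^{T-1}\Big(1-\frac D{M_i}\Big)^t\;\Big|\;v_+,v_-,U\Big].
\]
Changing the sign of $u_{i+1}$ exchanges $v_+$ and $v_-$, so $W_{i+1}$ has the required invariance. By conditional independence,
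\[
\E[W_{i+1}\mid v_+,U]=W_i(v_+,U)\,\E\big[1-(1-D/M_i)^T\mid v_+,U\big]\le W_i(v_+,U).
\]
This gives the bound on the marginal. The mass lost is $\E[D(1-D/M_i)^T]\le M_i/T\le\eps/s$.

To evaluate $W_{i+1}$, sample $\zeta$ and use an independent unbiased estimate for each factor. The result lies in $[0,M_iT]$. Finally, $W$ has a factor $w(x_\omega)$ for every $\omega$, so it vanishes unless all vertices lie in $\Ball$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tree}}

Let $W\le M_0$ be given by Lemma~\ref{lem:lift}, with $s$ chosen below. Put $L=M_0/\eps$ and $\eta=\frac\eps2L^{-1/\alpha}$. We build a decision tree on cubes whose queries have the form $\bar q(X)>t$. These events are invariant under sign changes, so the restriction $W_v$ of $W$ to a node $v$ is a cube weight. We assume that all sampling estimates have the required accuracy. This can be arranged with probability $1-\eps/M$. The algorithm outputs nothing if it exceeds the size bounds proved below.

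\paragraph{Processing a node}
Estimate $|W_v|$ to within $\eta/2$. If the estimate is below $3\eta/2$, declare $v$ a \emph{light} leaf, so that $|W_v|<2\eta$. Otherwise $|W_v|\ge\eta$. Let $\pi$ and $\mu$ be the normalized laws of the cube and its root at $v$. Then $\mu\le(M_0/\eta)\gamma$.

By Fact~\ref{fact:cw}, the covariance matrix under $\mu$ of the nonconstant Hermite polynomials of degree at most $K$ has least eigenvalue at least $1/\poly(M/\eps)$. So we can approximate the maximum of $\Var_\pi(\bar q)/\Var_\mu(q)$, and a maximizer, by sampling and an eigenvalue computation. Put $t_0=\sqrt\lambda/4$ and $t_i=2^it_0$. We either certify that $W_v$ is $(K,\lambda)$-balanced and make $v$ a leaf, or we find $q$ with
\[
|\E_\mu q|\le t_0/2,\qquad\E_\mu q^2\le2,\qquad\E_\pi\bar q^{\,2}\ge\lambda/2.
\]
In the second case, some $i\ge0$ has $\pi(|\bar q|>t_i)\ge8^{-i}/2$. Indeed, otherwise $\E\bar q^{\,2}\le t_0^2+\sum_i2t_i^28^{-i}=5\lambda/16$. By Fact~\ref{fact:cw}, $|q|\le n^{O(K)}\poly(M/\eps)$ on $\Ball$, and the same bound holds for $8^i$. So, possibly after negating $q$, we can find $i$ such that the event $E=\{\bar q>t_i\}$ has probability $\beta\ge8^{-i}/8$. We split $v$ according to $E$.

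\paragraph{Each split is visible from the root}
We claim that the mutual information and entropy under $\pi$ satisfy
\begin{equation}\label{eq:visible}
I(x;\Ind_E)\ge c\,H(\Ind_E),
\end{equation}
where $c>0$ depends only on $K$ and $\lambda$. We have $H(\Ind_E)\le\beta\log(e/\beta)\le4(i+1)\beta$. We now bound the information in two ways.

Let $\beta(x)=\pr[E\mid x]$. By symmetry, $\E[q(x)(\beta(x)-\beta)]=\E[\bar q\,\Ind_E]-\beta\E q\ge\beta t_0/2$. Cauchy--Schwarz gives $\Var\,\beta(x)\ge\beta^2t_0^2/8$. By Pinsker's inequality,
\[
I(x;\Ind_E)\ge2\Var\,\beta(x)\ge\beta\cdot8^{-i}t_0^2/32.
\]
Next, on $E$ we have $\|q_X\|_2>t_i$. By Fact~\ref{fact:hyper}, at least a fraction $\kappa=\frac9{16}9^{-K}$ of the vertices then have $|q|>t_i/2$. By symmetry, $\pr[|q(x)|>t_i/2\mid E]\ge\kappa$. The unconditional probability is at most $8/t_i^2$. Hence, when $t_i^2\ge8$,
\[
I(x;\Ind_E)\ge\beta\,\KL\big(\mathrm{law}(x\mid E)\,\|\,\mu\big)\ge\beta\big(\kappa\log(t_i^2/8)-\log2\big).
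\]
The second bound proves \eqref{eq:visible} when $i$ exceeds a constant depending on $K$ and $\lambda$. The first proves it for the remaining $i$.

Since $\beta(1-\beta)\ge\Var\,\beta(x)$, we also have $1-\beta\ge\beta t_0^2/8$. Thus each child of a split node has mass at least $1/(n^{O(K)}\poly(M/\eps))$. This bounds the size of the tree and the running time.

\paragraph{Light leaves have small total mass}
We output the weights at the balanced leaves. There are at most $M_0/\eta$ of them. The claimed bound on their total mass is trivial if $|W|<\eps$, so assume $|W|\ge\eps$.

Now let $\pi=W/|W|\le L\gamma$. Let $V$ be the leaf reached by $X\sim\pi$, and let $\pi_V,\mu_V$ be the conditional laws of $X$ and $x$. Summing \eqref{eq:visible} by the chain rule gives $cH(V)\le I(x;V)$. The $s+1$ Hadamard vertices are independent under $\gamma$, and each has law $\mu_V$ under $\pi_V$. Relative entropy with respect to a product measure is superadditive, so
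\[
cH(V)\le I(x;V)\le\E\KL(\mu_V\|\gamma)\le\frac{\E\KL(\pi_V\|\gamma)}{s+1}\le\frac{\log L+H(V)}{s+1}.
\]
Choose $s$ with $c(s+1)\ge2$. Then $H(V)\le\log L$. Each light leaf has probability at most $L^{-1/\alpha}$, so the light leaves have total probability at most $\alpha$. \qed

\subsection{Hypercontractive Pieces}

\begin{lemma}\label{lem:hyper}
Let $W$ be $(K,\lambda)$-balanced, with $2k\le K$ and $\lambda\le9^{-k}/2$. Then every $q$ of degree at most $k$ satisfies $\E_\mu q^4\le2\cdot9^k(\E_\mu q^2)^2$.
\end{lemma}

\begin{proof}
By symmetry, Fact~\ref{fact:hyper}, and balancedness applied to $q^2$,
\[
\E_\mu q^4=\E_\pi\|q_X\|_4^4\le9^k\E_\pi\big(\overline{q^2}\big)^2\le9^k\Big((\E_\mu q^2)^2+\lambda\E_\mu q^4\Big).\qedhere
\]
\end{proof}

Call a nonzero weight $\rho$ \emph{hypercontractive} if $\mu=\rho/|\rho|$ satisfies this inequality for $k=d$.

\begin{corollary}\label{cor:pieces}
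Given a $1$-weight $w$, we can sample in time $n^{O(d)}\poly(1/\eps)$ a random piece $\rho\le\poly(1/\eps)$ of $w$ with $\E[\,|\rho|\,\Ind\{\rho\text{ is hypercontractive}\}]\ge|w|/2-3\eps$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:tree} with $K=2d$, $\lambda=9^{-d}/2$ and $\alpha=1/2$. Pad the list with zeros to length $M'$, and output $M'W_j^\circ$ for a uniform $j$.
\end{proof}

\section{Cubes and Sandwiching Polynomials}\label{sec:sandwich}

For a Boolean function $f$ and a weight $\rho$, let $\gap_k(f,\rho)$ be the infimum of $\rho(q^+-q^-)$ over polynomials of degree at most $k$ with $q^-\le f\le q^+$ everywhere. The pair $(0,1)$ shows that $\gap_k(f,\rho)\le|\rho|$.

\begin{theorem}[Decomposition into Sandwiching Pieces]\label{thm:structure}
Fix $d$ and $\alpha$. There are a constant $k$ and a $\poly(n/\eps)$-time algorithm that, given a $1$-weight $w$, samples a random piece $\rho\le\poly(1/\eps)$ of $w$ such that every degree-$d$ PTF $f$ satisfies
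\[
\E\big[\,|\rho|-\gap_k(f,\rho)\big]\ge(1-\alpha)|w|-O(\eps).
\]
\end{theorem}

The proof uses two properties of polynomials on cubes, established in the next two subsections.

\subsection{Slices Determine the Scale of a Polynomial}

Call a face of $\{\pm1\}^s$ \emph{flat} for $F$ if $F$ vanishes on it, or if $F$ has constant sign on it and $\max|F|\le2\min|F|$ there. The next lemma is a qualitative relative of estimates of Kane~\cite{Kan14}. We prove it by Erd\H{o}s's antichain argument~\cite{Erd45}.

\begin{lemma}\label{lem:flat}
Fix $d$ and $m$. The fraction of $m$-dimensional faces that are not flat for $F$ tends to $0$ as $s\to\infty$, uniformly over $F:\{\pm1\}^s\to\R$ of degree at most $d$.
\end{lemma}

\begin{proof}
We induct on $d$, the case $d=0$ being trivial. Let $D_iF=F|_{\omega_i=1}-F|_{\omega_i=-1}$ and $\kappa=1/(2m)$. Call a pair $(\omega,i)$ \emph{steep} if $|D_iF(\omega)|>\kappa|F(\omega)|$. An $m$-dimensional face with no steep pair is flat. By a union bound, it suffices to show that the fraction of steep pairs tends to $0$.

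Fix $r$, and sample a pair by first choosing a random $r$-dimensional face. By induction, with probability $1-o(1)$ this face is flat for $D_iF$ for each of its $r$ directions $i$. Fix such a face. Let $a_i$ be the minimum of $|D_iF|$ on it, and number the directions so that $a_1\ge\dots\ge a_r$. If $(\omega,i)$ is steep, then $a_i>0$ and $|F(\omega)|<2a_i/\kappa$.

Fix the coordinates after the $i$-th. The first $i$ coordinates can be oriented so that $F$ increases by at least $a_i$ along every edge. So the set where $|F|<2a_i/\kappa$ is a union of at most $4/\kappa+1$ antichains. By Sperner's theorem, each has density at most $1/\sqrt i$. Averaging over $i$, the fraction of steep pairs is at most $2(4/\kappa+1)/\sqrt r+o(1)$. Since $r$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}[Scale of a Slice]\label{lem:scale}
Fix $d$ and $\alpha$. There are constants $s$ and $B\ge2$ such that, for every cube weight $W$ and every nonzero polynomial $p$ of degree at most $d$, some function $N(z)>0$ satisfies
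\[
\E_{z\sim\gamma}W^z\big(\{x:|p(x)|\notin[N(z)/B,\,BN(z)]\}\big)\le\alpha|W|.
\]
\end{lemma}

\begin{proof}
Choose $m\ge2d$ with $d/(m-d+1)\le\alpha/2$. Choose $s\ge m$ so that the fraction in Lemma~\ref{lem:flat} is at most $\alpha/2$. For $\omega\in\{\pm1\}^m$, define a linear function and a space of functions on $\{\pm1\}^m$ by
\[
\ell_\omega(\xi)=s+1-m+\sum_{i=1}^m\omega_i\xi_i,\qquad V_\omega=\{\ell_\omega G':\deg G'\le d-1\}.
\]
We first show that a nonzero $G$ lies in $V_\omega$ for at most an $\alpha/2$ fraction of $\omega$. Let $U_\omega$ be the operator that multiplies by $\sum_i\omega_i\xi_i$ and keeps the part one Fourier level higher. On level $j-1$ we have $U_\omega^*U_\omega-U_\omega U_\omega^*=(m-2j+2)I$. So $U_\omega$ is injective on level $j-1$ for $j\le d$. Therefore, if $G=\ell_\omega G'$ has degree $j$, then $\deg G'=j-1$, and the top-degree part of $G$ lies in the image of $U_\omega$.

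Average the orthogonal projection onto this image over $\omega$. The result commutes with sign changes and with permutations of coordinates, so it is scalar on level $j$. Taking traces, the scalar is $\binom m{j-1}/\binom mj\le d/(m-d+1)$. This proves the assertion.

Thus, for any set $\Omega\subseteq\{\pm1\}^m$ of density greater than $\alpha/2$, the function $G\mapsto\max_{\omega\in\Omega}\mathrm{dist}_\infty(G,V_\omega)$ is a norm. There are finitely many such sets. Hence there is a constant $\kappa>0$ such that every $G$ satisfies
\begin{equation}\label{eq:far}
\mathrm{dist}_\infty(G,V_\omega)\ge\kappa\|G\|_\infty\qquad\text{for all but an $\alpha/2$ fraction of }\omega.
\end{equation}

Let $X\sim W/|W|$ and let $I\subseteq[s]$ be a random set of size $m$. Let $G$ be the restriction of $p_X$ to the face through the root with free coordinates $I$, and put $N=\mathrm{dist}_\infty(G,V_{\one})$. By symmetry, Lemma~\ref{lem:flat} and \eqref{eq:far}, with probability at least $1-\alpha$ we have
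\[
\kappa|p(x)|\le\kappa\|G\|_\infty\le N\le\|G\|_\infty\le2|p(x)|.
\]
Fix a set $I$ for which this holds with probability at least $1-\alpha$ over $X$.

It remains to check that $N$ depends only on $z$. By \eqref{eq:root} and Taylor expansion, $p_X(\omega)-p(b(\omega,z))$ equals $c(\omega)$ times a polynomial in $\omega$ of degree at most $d-1$. On our face, $c=\ell_{\one}/(s+1)$. So the class of $G$ modulo $V_{\one}$ depends only on $z$. Take $B=\max(2,1/\kappa)$. Where $N(z)=0$ we may reset it to $1$, since $p\ne0$ almost everywhere.
\end{proof}

\subsection{Approximate Division on the Cube}

The constants in the next lemma do not depend on $s$.

\begin{lemma}\label{lem:divide}
Fix $d,\alpha,B$, a polynomial $Q(t)=(1+t^2)^j$, and a polynomial $P$ of degree at most $2j$. There are constants $k_0$ and $C$ such that, for every $s$, there is a map $F\mapsto a_F$ on functions on $\{\pm1\}^s$ with the following properties.
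\begin{enumerate}
\item It commutes with sign changes of the coordinates, and each value $a_F(\omega)$ is a polynomial of degree at most $k_0$ in the values of $F$.
\item If $\deg F\le d$, then $\|Q(F)a_F-P(F)\|_2\le C(1+\|F\|_2)^{k_0}$. If also $\|F\|_2\le B$, this norm is at most $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_h$ be the projection onto degree at most $h$. The function $r=P/Q$ is bounded and Lipschitz on $\R$. Suppose $\deg F\le d$ and $\|F\|_2\le B$. By Fact~\ref{fact:hyper}, $Q(F)$ has bounded norm of every fixed order.

We first show that, for a suitable constant $h$, some $a$ of degree at most $h$ has $\|Q(F)a-P(F)\|_2\le\alpha/2$. Take $a=\Pi_hT_t\,r(F)$. The total influence of $r(F)$ is $O(dB^2)$, since $r$ is Lipschitz. So $\|T_tr(F)-r(F)\|_2^2=O(1-t)$. Since $r$ is bounded, $\|T_tr(F)-r(F)\|_4^4=O(1-t)$ as well. By H\"older's inequality, we can fix $t<1$ with $\|Q(F)(T_tr(F)-r(F))\|_2\le\alpha/4$. Next,
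\[
\|(I-\Pi_h)T_tr(F)\|_{1+1/t}\le\|(I-\Pi_h)T_{\sqrt t}\,r(F)\|_2\le t^{h/2}\|r\|_\infty.
\]
Since $1+1/t>2$, H\"older's inequality gives $\|Q(F)(a-T_tr(F))\|_2\le\alpha/4$ for a large constant $h$.

We now compute a nearly optimal $a$ by a polynomial formula. Let $A=\Pi_hQ(F)^2\Pi_h$, acting on functions of degree at most $h$, and let $b=\Pi_h(Q(F)P(F))$. The minimizer of $\|Q(F)a-P(F)\|_2$ in this space is $A^{-1}b$. By Fact~\ref{fact:hyper}, every $F$ of degree at most $d$ satisfies
\[
I\preceq A\preceq3^h\|Q(F)\|_4^2\,I,\qquad\|A\|+\|b\|_2=O\big((1+\|F\|_2)^{4j}\big).
\]
Let $\Lambda$ be a constant that bounds $\|A\|$ when $\|F\|_2\le B$, and set
\[
a_F=\Lambda^{-1}\sum_{i=0}^{T-1}(I-A/\Lambda)^i\,b.
\]
When $\|F\|_2\le B$, we have $\|Q(F)(a_F-A^{-1}b)\|_2\le\sqrt\Lambda\,(1-1/\Lambda)^T\|b\|_2$. This is at most $\alpha/2$ for a large constant $T$. Property 1 is clear from the formula. The growth bound follows from the bounds on $A$ and $b$.
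\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

We prove the theorem with $O(9^d\alpha)$ in place of $\alpha$, which suffices.

\paragraph{Parameters}
Take $s_1$ and $B$ from Lemma~\ref{lem:scale}. By the Stone--Weierstrass theorem, the functions $P(t)/(1+t^2)^j$ with $\deg P\le2j$ are dense in the continuous functions on the circle $\R\cup\{\infty\}$. So we can choose two of them, $r_\pm=P_\pm/Q$ with $Q=(1+t^2)^j$, such that
\[
r_-(t)\le\Ind\{t\ge0\}\le r_+(t),\qquad r_+-r_-\le2\ \text{ on }\R,\qquad r_+-r_-\le\alpha\ \text{ when }1/B\le|t|\le B.
\]
Apply Lemma~\ref{lem:divide} to both, with norm bound $3B$. We may take a common $k_0\ge2j$ that is a power of two. Put $K=2dk_0$ and $k=4dk_0$. Let $\lambda\le9^{-dk_0}/2$ be a small constant, chosen below.

\paragraph{The algorithm}
Apply Lemma~\ref{lem:lift} to $w$ with $s=s_1$, obtaining $W$. Draw $z_1\sim\gamma$ and put $w'=W^{z_1}$. Apply Proposition~\ref{prop:tree} to $w'$ with parameters $K,\lambda,\alpha$, and pad its output with zeros to a list $W_1,\dots,W_{M'}$. Draw a uniform $i$ and $z\sim\gamma$, and output $\rho=M'W_i^z$. This is a random piece of $w$, bounded by $\poly(1/\eps)$.

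\paragraph{Analysis}
Let $f=\Ind\{p\ge0\}$. Fix $z_1$, and suppose that Proposition~\ref{prop:tree} succeeds. Divide $p$ by the number $N(z_1)$ from Lemma~\ref{lem:scale}, and let $Y=\{x:|p(x)|\notin[1/B,B]\}$. We claim that every $i$ satisfies
\begin{equation}\label{eq:leaf}
\E_{z\sim\gamma}\gap_k(f,W_i^z)\le7\alpha|W_i|+4\cdot9^d\,W_i^\circ(Y).
\end{equation}
The theorem follows by summing over $i$ and averaging over $z_1$. Indeed, $\sum_iW_i^\circ(Y)\le w'(Y)$, and the mean of $w'(Y)$ is at most $\alpha|w|$. The expected total mass of the $W_i$ is at least $(1-\alpha)|w|-O(\eps)$. The failure event costs only $O(\eps)$.

To prove \eqref{eq:leaf}, let $\pi$ and $\mu$ be the normalized laws for a nonzero $W_i$. We may assume $\mu(Y)<9^{-d}/4$, since otherwise the trivial bound on the gap suffices. By Lemma~\ref{lem:hyper} and Paley--Zygmund, $|p|>\|p\|_{L_2(\mu)}/2$ with probability greater than $9^{-d}/4$. Hence $\|p\|_{L_2(\mu)}\le2B$.

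Put $F=p_X$. Applying Lemma~\ref{lem:hyper} to $p,p^2,p^4,\dots,p^{k_0}$ gives $\E_\pi\|F\|_2^{4k_0}\le\E_\mu p^{4k_0}=O(1)$. Also, $\|F\|_2^2=\overline{p^2}$ has mean at most $4B^2$ and variance at most $\lambda\E_\mu p^4$. So $\pi(\|F\|_2>3B)=O(\lambda)$. The implied constants here depend neither on $\lambda$ nor on the dimension of the cubes.

Let $a_\pm$ be the value at the root of the function that Lemma~\ref{lem:divide} assigns to $F$ and $P_\pm$. Put $e_\pm=Q(p(x))a_\pm-P_\pm(p(x))$. By symmetry and Cauchy--Schwarz,
\[
\E_\pi e_\pm^2\le\alpha^2+C^2\E_\pi\big[(1+\|F\|_2)^{2k_0}\,\Ind\{\|F\|_2>3B\}\big]\le\alpha^2+O(\sqrt\lambda)\le2\alpha^2,
\]
where the last step fixes $\lambda$.

For fixed $z$, equation \eqref{eq:root} shows that $a_\pm$ and $e_\pm$ are polynomials in $x$ of degree at most $2dk_0$. Since $Q\ge1$, we have $|a_\pm-r_\pm(p)|\le|e_\pm|\le\frac12(\alpha+e_\pm^2/\alpha)$ for all $x$. Therefore the polynomials
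\[
q^\pm=a_\pm\pm\tfrac12\big(\alpha+e_\pm^2/\alpha\big)
\]
have degree at most $k$ and satisfy $q^-\le f\le q^+$. Finally,
\[
\E_\pi[q^+-q^-]\le\E_\mu[r_+(p)-r_-(p)]+2\alpha+\alpha^{-1}\E_\pi[e_+^2+e_-^2]\le7\alpha+2\mu(Y).
\]
This proves \eqref{eq:leaf}. \qed

\section{Learning Polynomial Threshold Functions using Cube Decompositions}\label{sec:learning}

\subsection{Comparing a Weight with a Sample}

Let $w$ be a $1$-weight, and let $\nu$ be a finitely supported measure on $\Ball$ of mass at most $1$. A \emph{$\theta$-test} is a function $g:\Ball\to[-1,1]$ with $w(g)-\nu(g)\ge\theta$. The \emph{mass check} estimates $|w|$. It either certifies that $\big||w|-\nu(1)\big|\le\eps$, or returns one of $g=\pm1$ as an $(\eps/4)$-test.

Call a polynomial $q$ of degree at most $k$ \emph{admissible} for a weight $\rho$ if $q=0$, or if $|\rho|\ge\eps$ and $\rho(|q|)\le2|\rho|$.

\begin{lemma}[Moment Check]\label{lem:match}
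Fix $k$, and let $\rho\le M$ be a random piece of $w$, with $M=\poly(1/\eps)$. There is $\theta\le\eps/4$, with $1/\theta=n^{O(k)}\poly(1/\eps)$, such that the following holds for every $\delta>0$. Given $J=n^{O(k)}\poly(1/\eps)\log(1/\delta)$ independent copies $\rho_1,\dots,\rho_J$, a polynomial-time algorithm does one of the following with probability at least $1-\delta$.
\begin{enumerate}
\item It returns a $\theta$-test that is described by, and can be evaluated with, $Jn^{O(k)}\poly(1/\eps)$ bits and operations.
\item It certifies that there are measures $\nu_j\ge0$ with $\sum_j\nu_j\le\nu$ such that $\sum_j|\nu_j(q_j)-\rho_j(q_j)/J|\le\eps$ whenever each $q_j$ is admissible for $\rho_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact~\ref{fact:cw}, admissible polynomials have coefficients at most $C_1=\poly(1/\eps)$ in absolute value. Put $\tau=\eps/(6C_1)$. Let $\Lambda$ bound $\|\He\|_1$ on $\Ball$, and put $\theta=\tau/\Lambda$.

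Let $\bar\rho=\frac1J\sum_j\rho_j$. The quantity $\|\bar\rho-\E\rho\|_{L_1(\gamma)}$ has mean at most $M/\sqrt J$, and changing one $\rho_j$ changes it by at most $M/J$. By the bounded differences inequality, we may assume that it is at most $\tau/\Lambda$. Compute estimates $m_j$ with $\|m_j-\rho_j(\He)\|_1\le\tau$, and solve the linear program
\[
\min_{\nu_j\ge0,\ \sum_j\nu_j\le\nu}\ \sum_j\|\nu_j(\He)-m_j/J\|_1\;=\;\max_{\|v_j\|_\infty\le1}\ \frac1J\sum_j\langle v_j,m_j\rangle-\nu(g_v),
\]
where $g_v=\max\{0,\max_j\langle v_j,\He\rangle\}$. The equality is linear programming duality.

If the value is at most $5\tau$, the second alternative holds. Otherwise, round an optimal $v$ to $O(\log(M\Lambda/\tau))$ bits per entry, losing at most $\tau$ in the objective. Since $0\le g_v\le\Lambda$ and $\E\rho\le w$,
\[
\nu(g_v)\le\frac1J\sum_j\rho_j(\langle v_j,\He\rangle)-3\tau\le\bar\rho(g_v)-3\tau\le w(g_v)-2\tau.
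\]
So $g_v/\Lambda$ is a $\theta$-test.
\end{proof}

Write $f_y=\Ind\{f=y\}$ for $y\in\{0,1\}$. The passage from sandwiching to fooling in the next corollary is standard; see, e.g.,~\cite{GKK23}.

\begin{corollary}\label{cor:fool}
Run the mass check, and run the moment check with the pieces of Theorem~\ref{thm:structure}. Fix a degree-$d$ PTF $f$. Except with probability $O(\delta)$, if neither check returns a test, then $|\nu(f_y)-w(f_y)|\le\alpha|w|+O(\eps)$ for both $y$.
\end{corollary}

\begin{proof}
The functions $f_0$ and $f_1$ have the same gap. If $|\rho_j|\ge\eps$, choose $q_j^-\le f_y\le q_j^+$ with $\rho_j(q_j^+-q_j^-)\le\min\{|\rho_j|,\gap_k(f,\rho_j)+\eps\}$. Then $q_j^-$ is admissible, because $|q_j^-|\le1+q_j^+-q_j^-$. If $|\rho_j|<\eps$, take $q_j^-=0$. By Lemma~\ref{lem:match} and Hoeffding's inequality,
\[
\nu(f_y)\ge\sum_j\nu_j(q_j^-)\ge\E[\rho(f_y)-\gap_k(f,\rho)]-O(\eps).
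\]
Since $\E\rho\le w$, we have $\E\rho(f_y)\ge w(f_y)-|w|+\E|\rho|$. Theorem~\ref{thm:structure} now gives $\nu(f_y)\ge w(f_y)-\alpha|w|-O(\eps)$. The upper bound follows from the lower bound for $f_{1-y}$ and the mass check.
\end{proof}

\subsection{The Algorithm}

Give each example mass one over the sample size. Let $P_y$ be the measure of the observed points in $\Ball$ with label $y$. Write $\clip(t)=\min(1,\max(0,t))$. We maintain scores $S_0,S_1:\Ball\to\R$, and set
\[
a_y=\clip(S_y),\qquad\varphi_y=\clip(2-S_y).
\]
The function $a_y$ models the density of label $y$. The function $\varphi_y$ filters out excess examples. Note that $\varphi_y=1$ wherever $a_y<1$.

Fix $\eta\in(0,1/2)$. We divide $\Ball$ into at most $32$ \emph{cells}. The cell of $x$ records whether $a_1(x)>a_0(x)$, and which of the sets $[0,\eta]$, $(\eta,1-\eta)$, $[1-\eta,1)$, $\{1\}$ contains each $a_y(x)$. To \emph{check the pair $(y,\chi)$}, where $\chi:\Ball\to[0,1]$, means to run a check on $w=\chi a_y$ and $\nu=\chi\varphi_yP_y$.

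\begin{center}
\fbox{\parbox{0.93\linewidth}{
\textbf{Fitting the Label Densities.} Start from $S_0=S_1=0$.
\begin{enumerate}
\item Run the mass check on $(y,\Ind_T)$ for both labels $y$ and every cell $T$.
\item For Theorem~\ref{thm:main}: run the moment check on the same pairs, using the pieces of Theorem~\ref{thm:structure} with parameter $\eta^2$.

For Theorem~\ref{thm:fast}: run the moment check with $k=4d$ on $(0,a_1)$ and $(1,a_0)$. Both pairs have $w=a_0a_1$. Use the same pieces, from Corollary~\ref{cor:pieces}, for both.
\item If the check of some $(y,\chi)$ returned a test $g$, replace $S_y$ by $S_y-\frac\theta2\chi g$ and go to Step 1. Otherwise stop.
\end{enumerate}}}
\end{center}

\paragraph{Running time}
Consider the potential
\[
\Psi=\sum_{y}\left(\int_{\Ball}\int_0^{S_y(x)}\clip(t)\,dt\,d\gamma(x)-\int\int_0^{S_y(x)}\clip(2-t)\,dt\,dP_y(x)\right).
\]
It starts at $0$ and is always at least $-3/2$. When $S_y$ moves in the direction $-\chi g$, the derivative of $\Psi$ is initially $\nu(g)-w(g)\le-\theta$, and this derivative is $2$-Lipschitz. So each update lowers $\Psi$ by at least $\theta^2/4$, and there are at most $6/\theta^2$ updates. We enforce this limit and take $\delta$ to be a small multiple of $\theta^2$. Then all checks are correct with probability $0.98$.

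The scores are evaluated at a point by replaying the updates in order. In particular, evaluating them does not involve cubes. The total time is polynomial in $n^k$ and the sample size, times $\poly(1/\eps)$.

\paragraph{Sample size}
The final scores are described by $n^{O(k)}\poly(1/\eps)$ bits, regardless of the sample size. Let $\hat\gamma$ be the empirical distribution of the clean points. By a union bound over all descriptions, $n^{O(k)}\poly(1/\eps)$ examples ensure, with probability $0.98$, that
\[
\Big|\int_Tf_y\,d\hat\gamma-\int_Tf_y\,d\gamma\Big|\le\eps\qquad\text{for every possible cell $T$ and both }y.
\]
Let $A_y$ and $R_y$ be the measures of the inserted and the removed examples with label $y$. The measures $A=A_0+A_1$ and $R=R_0+R_1$ each have mass at most $\opt$. For every cell $T$,
\begin{equation}\label{eq:noise}
\int_Tf_{1-y}\,dP_y\le A_y(T),\qquad\int_Tf_y\,dP_y\ge\int_Tf_y\,d\gamma-R_y(T)-\eps.
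\end{equation}
Below, integrals without a named measure are taken with respect to $\gamma$. Predictions outside $\Ball$ are arbitrary and cost at most $\eps$.

\subsection{Proof of Theorem~\ref{thm:main}}

Take $\eta\le1/8$ to be a small multiple of $\alpha$. Put $e_{T,y}=\eta^2\int_Ta_y+C\eps$, for a large constant $C$. At termination, Corollary~\ref{cor:fool} gives, for all $T,y,y'$,
\begin{equation}\label{eq:fooled}
\Big|\int_Ta_yf_{y'}-\int_T\varphi_yf_{y'}\,dP_y\Big|\le e_{T,y}-\eps.
\end{equation}
Together with \eqref{eq:noise}, this implies
\begin{equation}\label{eq:charge}
\int_Ta_yf_{1-y}\le A_y(T)+e_{T,y},\qquad\int_T(1-a_y)f_y\le R_y(T)+e_{T,y}.
\end{equation}
For the second inequality, note that either $a_y=1$ on $T$, which makes it trivial, or $\varphi_y=1$ on $T$.

Call $T$ \emph{confident for $y$} if $a_y\ge1-\eta$ and $a_{1-y}\le\eta$ on $T$. Call it \emph{uncertain} if it is confident for neither label. Call the pair $(T,y)$ \emph{used} unless $T$ is confident for $y$. We will need only the used pairs, so we bound
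\[
e=\sum_{\text{used}}e_{T,y}\qquad\text{and}\qquad\Delta=\sum_{\text{used}}\int_T|a_y-f_y|.
\]
By \eqref{eq:charge}, $\Delta\le2\opt+2e$. On an uncertain cell, $|a_0-f_0|+|a_1-f_1|\ge\eta$ pointwise. For a used pair with a confident cell, $a_y\le\eta$, so $a_y\le|a_y-f_y|$. Hence $\sum_{\text{used}}\int_Ta_y\le2\Delta/\eta$, and $e\le2\eta\Delta+O(\eps)$. Combining the two bounds gives
\begin{equation}\label{eq:total}
e\le8\eta\,\opt+O(\eps).
\end{equation}

\paragraph{Strong contamination}
Define $H=y$ on cells that are confident for $y$, and $H=(1+a_1-a_0)/2$ on uncertain cells. On an uncertain cell, $|H-f|=\frac12(|a_0-f_0|+|a_1-f_1|)$. So \eqref{eq:charge} gives
\[
\int_T|H-f|\le\tfrac12\big(A(T)+R(T)\big)+e_{T,0}+e_{T,1}.
\]
On a cell that is confident for $1-y$, it gives
\[
\int_T|H-f|=\int_Tf_y\le\frac1{1-\eta}\int_T(1-a_y)f_y\le\frac{R(T)+e_{T,y}}{1-\eta}.
\]
Summing and using \eqref{eq:total}, we get $\int|H-f|\le(3/2+O(\eta))\opt+O(\eps)$. If only labels are changed, then $A(T)=R(T)$ for every $T$, and the same sum is at most $(1+O(\eta))\opt+O(\eps)$.

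To obtain a Boolean hypothesis, draw $\xi\in[0,1]$ and $\xi'\in[0,\eps^{-6}]$ uniformly. Let $U(x)$ be the fractional part of $\xi+\xi'x_1$, and output $h(x)=\Ind\{U(x)<H(x)\}$. Its expected error is $\int|H-f|$. If $|x_1-x_1'|\ge\eps^3$, the pair $(U(x),U(x'))$ is within total variation distance $\eps^3$ of uniform. So the error of $h$ has variance $O(\eps^3)$, and Chebyshev's inequality completes the proof of (i).

\paragraph{Agnostic learning}
Fix a PTF $f$ with error at most $\opt+\eps$. With high probability, the sample is labeled by $f$ with at most an $(\opt+2\eps)$-fraction of the labels changed. So \eqref{eq:fooled} and \eqref{eq:total} apply, and $P_0+P_1=\hat\gamma$ on $\Ball$. Output $h=\Ind\{a_1>a_0\}$.

On a cell $T$, let $y$ be the label that $h$ does not predict. Then $a_y\le a_{1-y}$ on $T$, and $(T,y)$ is used. The empirical error of $h$ on $T$ exceeds that of $f$ by
\begin{equation}\label{eq:excess}
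\int_Tf_y\,dP_y-\int_Tf_y\,dP_{1-y}.
\end{equation}
The first term is at most $\int_Ta_yf_y+e_{T,y}$. This follows from \eqref{eq:fooled} if $a_y<1$ on $T$, and from $P_y\le\hat\gamma$ if $a_y=1$.

If $T$ is uncertain, the second term is at least $\int_Ta_{1-y}f_y-e_{T,1-y}$, so \eqref{eq:excess} is at most $e_{T,0}+e_{T,1}$. If $T$ is confident, the two terms sum to at least $\int_Tf_y-\eps$, and $a_y\le1/2$. So \eqref{eq:excess} is at most $2e_{T,y}+\eps$.

By \eqref{eq:total}, the empirical error of $h$ is at most $(1+O(\eta))\opt+O(\eps)$. The same union bound over descriptions transfers this to the true error. This proves (ii). \qed

\subsection{Proof of Theorem~\ref{thm:fast}}

Take $\eta=1/3$ and output $h=\Ind\{a_1>a_0\}$. Since $k=4d$, the sample and time bounds are $n^{O(d)}\poly_d(1/\eps)$.

We first bound $|w|=\int a_0a_1$. The polynomial $\psi(t)=(-t+t^2-t^4)/4$ satisfies $\psi(t)\le\Ind\{t<0\}$. Consider a hypercontractive piece $\rho_j$ with $|\rho_j|\ge\eps$. Let $p_j$ be the positive multiple of $p$ whose second moment under $\rho_j/|\rho_j|$ is $v=1/(4\cdot9^d)$. Its fourth moment is at most $v/2$. The polynomials $\psi(p_j)\le f_0$ and $\psi(-p_j)\le f_1$ are admissible, and
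\[
\rho_j\big(\psi(p_j)+\psi(-p_j)\big)=\tfrac12\rho_j(p_j^2-p_j^4)\ge\frac{|\rho_j|}{16\cdot9^d}.
\]
For all other pieces, use the zero polynomial. Let $\nu^y=a_{1-y}\varphi_yP_y$. Both moment checks passed with the same pieces. So \eqref{eq:noise}, Lemma~\ref{lem:match}, Corollary~\ref{cor:pieces} and Hoeffding's inequality give
\[
\opt\ge\nu^1(f_0)+\nu^0(f_1)\ge\frac{|w|}{32\cdot9^d}-O(\eps).
\]

Now consider a cell $T$. Suppose first that $a_0,a_1\le1/3$ on $T$. The mass checks and \eqref{eq:noise} give
\[
\gamma(T)\le P_0(T)+P_1(T)+R(T)+O(\eps)\le\tfrac23\gamma(T)+R(T)+O(\eps),
\]
so $\gamma(T)\le3R(T)+O(\eps)$.

Otherwise, let $y$ be the label that $h$ does not predict on $T$. Then $a_{1-y}>1/3$, so $a_y\le3a_0a_1$. The error on $T$ is $\int_Tf_y\le\int_Ta_y+R(T)+O(\eps)$. This is trivial if $a_y=1$ on $T$, and otherwise follows from \eqref{eq:noise} and the mass check.

The total error is at most $3\opt+3|w|+O(\eps)\le100\cdot9^d\,\opt+O(\eps)$. \qed

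\section{Statistical Query Lower Bound}\label{sec:sq}

We prove Theorem~\ref{thm:sq} by the hidden-direction method of~\cite{DKS17}. The adversary uses its deletions to hide a thin slab. It uses its insertions to make a second region ambiguous.

\paragraph{A moment-matching distribution}
Fix an integer $k\ge6C$, and let $G$ be the standard normal density. For small $\delta$, let $I=[-t,t]$ have Gaussian measure $\delta$. The numbers $m_j=\int x^j(\Ind_I-\delta)G\,dx$ satisfy $m_0=0$ and $|m_j|=O_k(\delta)$ for $j\le k$. Choose polynomials $\phi_1,\dots,\phi_k$ with $\int_1^2x^i\phi_j\,dx=\Ind\{i=j\}$ for $0\le i\le k$, and truncate them to $[1,2]$. For $L\ge1$, put
\[
g(x)=\sum_{j=1}^km_jL^{-j-1}\phi_j(x/L).
\]
Then $\int x^ig\,dx=m_i$ for $0\le i\le k$. Also, $g$ is supported on $[L,2L]$, with $\|g\|_1=O_k(\delta/L)$ and $\|g\|_\infty=O_k(\delta)$.

Choose $L$ so that $\|g\|_1\le\alpha\delta/4$. Then choose $\delta<\alpha/2$ so small that $t<L$ and $|g|\le G$. The function $G'=(G\,\Ind_{I^c}+g)/(1-\delta)$ is a probability density whose first $k$ moments are Gaussian. Set $\opt=(1+\alpha/4)\delta$.

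\paragraph{The hard instances}
Let $E=\{x:x_1>t'\}$ have measure $\delta$. For a unit vector $v\perp e_1$, let $E_v=\{x:v\cdot x\in I\}$. Let $\gamma_v$ have density $G'$ in direction $v$ and be standard Gaussian on $v^\perp$. Let $D_v$ consist of the measure $(1-\delta)\gamma_v$ with label $0$ and the measure $\Ind_E\gamma$ with label $1$. Define $D_0$ in the same way, with $\gamma$ in place of $\gamma_v$. Consider the PTFs
\[
f_{v,0}=\Ind\{t^2-(v\cdot x)^2\ge0\},\qquad f_{v,1}=\Ind\{(t^2-(v\cdot x)^2)(t'-x_1)\ge0\}.
\]
Up to null sets, these are the indicators of $E_v$ and of $E_v\triangle E$.

The clean distribution for $f_{v,0}$ shares mass at least $1-\delta-\|g\|_1$ with $D_v$, namely the label-$0$ points outside $E_v$. The clean distribution for $f_{v,1}$ shares mass at least $(1-\delta)^2-\|g\|_1$ outside $E_v\cup E$, and mass $\delta(1-\delta)$ on $E\setminus E_v$. So $D_v$ is within total variation distance $\opt$ of both.

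\paragraph{Analysis}
Suppose $u\in L_2(G)$ is orthogonal to all polynomials of degree at most $j$, and put $u_v(x)=u(v\cdot x)$. The Hermite expansion gives $|\langle u_v,u_{v'}\rangle|\le|v\cdot v'|^{j+1}\|u\|_2^2$. The norm of the operator $\E_v[u_v\otimes u_v]$ is at most its Hilbert--Schmidt norm. So, for independent uniform $v,v'$ and any $q$ with $|q|\le1$,
\begin{equation}\label{eq:corr}
\E_v\langle q,u_v\rangle^2\le\big(\E_{v,v'}\langle u_v,u_{v'}\rangle^2\big)^{1/2}=O(n^{-(j+1)/2}).
\end{equation}

Fix the coins of the algorithm, and answer its queries according to $D_0$. Its output $h$ is then independent of $v$. Apply \eqref{eq:corr} with $u=G'/G-1$ and $j=k$. By Markov's inequality and a union bound, all the answers are valid for $D_v$, except with probability $O(n^{3C-(k+1)/2})=o(1)$ over $v$.

Let $h'=h\,\Ind_{E^c}$. Applying \eqref{eq:corr} with $u=\Ind_I-\delta$ and $j=0$ shows that $\int h'\Ind_{E_v}=\delta\int h'+o(1)$ with probability $1-o(1)$. In that case, the error of $h$ outside $E$ is, for either target,
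\[
\int h'+\delta(1-\delta)-2\int h'\Ind_{E_v}\ge\delta(1-\delta)-o(1).
\]
On $E$ the two targets are complementary, so $h$ has error at least $\delta/2$ there for one of them. For a random $v$ and a random choice of the two targets, the error is therefore at least $(3/2-\delta)\delta-o(1)$ with probability at least $1/2-o(1)$. For large $n$, this error exceeds $(3/2-\alpha)\opt$. \qed

\begin{thebibliography}{DKKLZ24}
\small

\bibitem[ABL17]{ABL17} P. Awasthi, M.-F. Balcan, and P. M. Long. The power of localization for efficiently learning linear separators with noise. \emph{J. ACM}, 2017.

\bibitem[Akh65]{Akh65} N. I. Akhiezer. \emph{The Classical Moment Problem}. Oliver and Boyd, 1965.

\bibitem[BEK02]{BEK02} N. Bshouty, N. Eiron, and E. Kushilevitz. PAC learning with nasty noise. \emph{Theoret. Comput. Sci.}, 2002.

\bibitem[Bla26]{Bla26} G. Blanc. Robust learning with optimal error. arXiv:2604.02555, 2026.

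\bibitem[BRS11]{BRS11} B. Barak, P. Raghavendra, and D. Steurer. Rounding semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.

\bibitem[CW01]{CW01} A. Carbery and J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.}, 2001.

\bibitem[Dan15]{Dan15} A. Daniely. A PTAS for agnostically learning halfspaces. \emph{COLT}, 2015.

\bibitem[DIKM26]{DIKM26} I. Diakonikolas, G. Iakovidis, D. M. Kane, and M. Ma. Gaussian partitioning for reliable learning of multi-index models. arXiv:2611.05264, 2026.

\bibitem[DKKLZ24]{DKKLZ24} I. Diakonikolas, D. M. Kane, V. Kontonis, S. Liu, and N. Zarifis. Super non-singular decompositions of polynomials and their application to robustly learning low-degree PTFs. arXiv:2404.00529, 2024.

\bibitem[DKM26]{DKM26} I. Diakonikolas, D. M. Kane, and M. Ma. \emph{FOCS}, 2026. Cited as described in~\cite{DIKM26}.

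\bibitem[DKPZ21]{DKPZ21} I. Diakonikolas, D. M. Kane, T. Pittas, and N. Zarifis. The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. \emph{COLT}, 2021.

\bibitem[DKR23]{DKR23} I. Diakonikolas, D. M. Kane, and L. Ren. Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. \emph{ICML}, 2023.

\bibitem[DKS17]{DKS17} I. Diakonikolas, D. M. Kane, and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}, 2017.

\bibitem[DKS18]{DKS18} I. Diakonikolas, D. M. Kane, and A. Stewart. Learning geometric concepts with nasty noise. \emph{STOC}, 2018.

\bibitem[Eld20]{Eld20} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields}, 2020.

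\bibitem[Erd45]{Erd45} P. Erd\H{o}s. On a lemma of Littlewood and Offord. \emph{Bull. Amer. Math. Soc.}, 1945.

\bibitem[GKK23]{GKK23} A. Gollakota, A. R. Klivans, and P. K. Kothari. A moment-matching approach to testable learning and a new characterization of Rademacher complexity. \emph{STOC}, 2023.

\bibitem[Gow01]{Gow01} W. T. Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.}, 2001.

\bibitem[Kan11]{Kan11} D. M. Kane. $k$-independent Gaussians fool polynomial threshold functions. \emph{CCC}, 2011.

\bibitem[Kan14]{Kan14} D. M. Kane. The correct exponent for the Gotsman--Linial conjecture. \emph{Comput. Complexity}, 2014.

\bibitem[KKMS08]{KKMS08} A. Kalai, A. Klivans, Y. Mansour, and R. Servedio. Agnostically learning halfspaces. \emph{SIAM J. Comput.}, 2008.

\bibitem[KSTV26]{KSTV26} A. R. Klivans, K. Stavropoulos, S. Tikhonov, and A. Vasilyan. Efficient robust learning at the information-theoretic limit. arXiv:2609.17655, 2026.

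\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[STW24]{STW24} L. Slot, S. Tiegel, and M. Wiedmer. Testably learning polynomial threshold functions. \emph{NeurIPS}, 2024.

\bibitem[Sze14]{Sze14} B. Szegedy. An information theoretic approach to Sidorenko's conjecture. Preprint, 2014.

\bibitem[TTV09]{TTV09} L. Trevisan, M. Tulsiani, and S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. \emph{CCC}, 2009.

\end{thebibliography}

\end{document}
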